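\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Hilbert Irreducibility at Torsion Points of Abelian Varieties}
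\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thornhill proved that a Galois extension $L$ of a Hilbertian field $K$ is Hilbertian if its group is a closed subgroup of $\prod_p\GL_n(\Z_p)$. The main example is $L=K(A_{\tor})$. For $K$ finitely generated of characteristic zero we prove an explicit irreducibility theorem over the same fields: a cover of an abelian variety with no nontrivial unramified subcover has irreducible fibres over $L(A_{\tor})$ at all torsion points outside a proper closed subset. We obtain Zannier's conjecture on torsion points for every abelian variety.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{cover} we mean a finite surjective morphism from a normal, geometrically irreducible variety. Zannier proposed the following form of Hilbert's irreducibility theorem for torsion fields.

\begin{conjecture*}\cite[\S2]{Za10}
Let $A$ be an abelian variety over a number field $K$, and let $\pi:Y\to A$ be a cover. If the torsion points lying in $\pi(Y(K(A_{\tor})))$ are Zariski dense in $A$, then $\pi$ is unramified.
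\end{conjecture*}

Jarden \cite{J10} showed that $K(A_{\tor})$ is Hilbertian. Thornhill \cite{Th13} proved that every closed subgroup of $\prod_p\GL_n(\Z_p)$ is \emph{Galois-Hilbertian}: a Galois extension of a Hilbertian field whose group is a quotient of such a subgroup is again Hilbertian. Bary-Soroker, Fehm and Wiese \cite{BFW16} extended this to all intermediate fields. These theorems say that good specializations exist, whereas the conjecture says where they are.

The analogue of the conjecture for tori is due to Dvornicich and Zannier \cite{DZ07}. For abelian varieties the closest work is that of Bary-Soroker, Fehm and Petersen \cite{BFP23}. Building on \cite{CDJLZ22}, they proved the weak Hilbert property over abelian extensions under a hypothesis of infinite rank, and over $\Q(A_{\tor})$ for elliptic curves defined over $\Q$. Their method relies on points of infinite order.

We work with Thornhill's class of groups.

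\begin{definition}
A Galois extension is \emph{linear} if its group is isomorphic to a closed subgroup of $\prod_p\GL_n(\Z_p)$ for some $n$.
\end{definition}

\begin{rem}\label{rem:enlarge}
In characteristic zero $K(A_{\tor})/K$ is linear. A compositum of two linear extensions is linear, and so is $LK'/K'$ if $L/K$ is linear and $K'/K$ is finite. In the proofs we may therefore enlarge $K$ by a finite extension and assume that $L\supseteq K(A_{\tor})$.
\end{rem}

Our main result reads as follows.

\begin{theorem*}
Let $K$ be a finitely generated field of characteristic zero, $L/K$ a linear extension, $A$ an abelian variety over $K$, and $\pi:Y\to A$ a cover.
\begin{enumerate}
\item If $\pi$ is ramified, then $A_{\tor}\cap\pi(Y(L))$ is not Zariski dense in $A$.
\item If $\pi$ has no unramified subcover of degree $>1$ over $\bar K$, then $\pi^{-1}(x)$ is irreducible over $L(x)$ for all $x\in A_{\tor}$ outside a proper closed subset of $A$.
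\end{enumerate}
\end{theorem*}

The case $L=K(A_{\tor})$ of (1) is Zannier's conjecture. It follows that $A$ has the weak Hilbert property over $K(A_{\tor})$, with no hypothesis on ranks. For an elliptic curve, (2) makes Thornhill's theorem explicit. If $\xi$ is a Weierstrass $x$-coordinate and $f(T,X)$ is absolutely irreducible, with branch points distinct from those of $\xi$, then $f(\xi(x),X)$ is irreducible over $K(A_{\tor})$ for all but finitely many torsion points $x$.

Unlike Thornhill's theorem, ours needs a hypothesis on $K$ beyond Hilbertianity: it fails for constant covers over the Hilbertian field $\bar\Q(T)$. We do not give an effective bound for the exceptional set.

Here is the plan of the proof. Suppose that a torsion point $x$ of large order $N$ lifts to $y\in Y(L)$. As in \cite{Th13}, the hypothesis on the group enters through the theorem of Larsen and Pink. Together with Serre's theorem on homotheties, it shows that many multiples $ax$ lift over essentially the same field as $x$. This gives many independent algebraic functions whose expansions at $x$ have coefficients in one field of degree $N^{O(1)}$. We rule this out by Bost's method of slopes \cite{Bo01}. The arithmetic gain, of size $\log N$, comes from the ramification of $K(x)$, which we measure by Fontaine's pairing \cite{Fo82}. To keep the loss below the gain, we use only monomials in a bounded number of the functions, and we clear the denominators of each function separately. The idea of turning one exceptional function into too many was used, in a different setting, by Calegari, Dimitrov and Tang \cite{CDT25}.

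We use the following conventions over a number field $K$.
\begin{itemize}
\item Places $v$ are places of $\bar K$, with $|p|_v=1/p$ if $v\mid p$. The sum $\sum_v$ is computed over any large enough number field $E$, with weights $[E_v:\Q_v]/[E:\Q]$.
\item The different of an extension is denoted by $\fd$.
\item Implied constants, and constants called $C$, depend only on $K$, $A$, $Y$ and $n$ unless we say otherwise.
\end{itemize}

\section{Results}

We start with the property of linear extensions that we need.

\begin{lemma}\label{lem:group}
For all $n$ and $d$ there is $c\geq1$ with the following property. If $V$ is a closed subgroup of $\prod_p\GL_n(\Z_p)$ and $\sigma\in\prod_p\GL_n(\Z_p)$ normalizes $V$, then $\sigma^c$ normalizes every open subgroup of $V$ of index at most $d$.
\end{lemma}

\begin{proof}
Let $\bar V$ be the quotient of $V$ by the intersection of these subgroups. It embeds in a power of $S_d$. We show that a bounded power of $\sigma$ acts trivially on $\bar V$. If an automorphism of a group of exponent dividing $d!$ is trivial on a normal subgroup and on the quotient, then its $d!$-th power is trivial. So it is enough to treat the factors of a $\sigma$-stable normal series of bounded length.

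For $p>d$ let $G_p\leq\GL_n(\F_p)$ be generated by the images of $V$ and $\sigma$. By \cite[Thm. 0.2]{LP11}, $G_p$ has normal subgroups $\Gamma_{p,1}\supseteq\Gamma_{p,2}\supseteq\Gamma_{p,3}$ such that $[G_p:\Gamma_{p,1}]$ is bounded in terms of $n$, $\Gamma_{p,1}/\Gamma_{p,2}$ is a product of simple groups of Lie type in characteristic $p$, $\Gamma_{p,2}/\Gamma_{p,3}$ is abelian of order prime to $p$, and $\Gamma_{p,3}$ is a $p$-group. Let $V_0$ be the kernel of $V\to\prod_{p\leq d}\GL_n(\Z_p)$. For $i=1,2,3$ let $V_i$ consist of the elements of $V_0$ that map into $\Gamma_{p,i}$ for all $p>d$. Let $\bar V_i$ be the image of $V_i$ in $\bar V$.

The group $\prod_{p\leq d}\GL_n(\Z_p)$ has finite rank \cite[Ch. 5]{DDMS99}. Hence $\bar V/\bar V_0$ has boundedly many generators. It satisfies the laws of $S_d$, so its order is bounded. A bounded power of $\sigma$ lies in every $\Gamma_{p,1}$, and so acts trivially on $V_0/V_1$. The projections of $V_1/V_2$ are normal in the groups $\Gamma_{p,1}/\Gamma_{p,2}$. Therefore every composition factor of $V_1/V_2$ has order divisible by a prime $>d$, and $\bar V_1=\bar V_2$. For the same reason $\bar V_3=1$. Finally, $\Gamma_{p,2}/\Gamma_{p,3}$ acts faithfully on the semisimplification of the $G_p$-module $\bar\F_p^{\,n}$. It does so through at most $n$ characters, which $\sigma$ permutes. Thus $\sigma^{n!}$ acts trivially on $V_2/V_3$.
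\end{proof}

Until Theorem \ref{thm:main}, $K$ is a number field, $A$ has dimension $g\geq1$, and $L\supseteq K(A_{\tor})$ is linear. We assume that $A$ is semistable, and that $A[3]$ and all elements of $R=\mathrm{End}(A_{\bar K})$ are defined over $K$. We fix a norm $\|\cdot\|$ on $R\otimes\mathbb R$.

\begin{corollary}\label{cor:conj}
For each $d$ there is $c\geq1$ with the following property. Let $z\in A_{\tor}$ have order $N$, let $K'\subseteq L$ be an extension of $K(z)$ of degree at most $d$, and let $q$ be prime to $N$. Then some $\sigma\in\Gal(L/K)$ satisfies $\sigma z=q^cz$ and $\sigma K'=K'$.
\end{corollary}

\begin{proof}
By Serre's theorem (\cite{Se86}, \cite[Thm. 3]{Wi02}) there is $c_0$ such that every $c_0$-th power in $\hat\Z^\times$ acts on $A_{\tor}$ as an element of $\Gal(L/K)$. Such an element normalizes $V=\Gal(L/K(z))$. Apply Lemma \ref{lem:group}.
\end{proof}

We next measure the ramification of a torsion point in each cotangent direction. Let $\Omega=H^0(A,\Omega^1_A)\otimes\bar K$. It has a norm $\|\cdot\|_v$ at every place. At finite places we use the N\'eron model, and at the infinite places of $K$ we fix hermitian norms.

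Let $v\mid p$, let $O_v$ be the ring of integers of $\bar K_v$, and let $D_v=\Omega_{O_v/O_{K_v}}$. We recall three facts from \cite{Fo82}. First, $D_v\cong\bar K_v/O_v$. Second, $\Omega_{O_v/O_\kappa}=D_v/D_v[\fd_{\kappa/K_v}]$ for a finite extension $\kappa/K_v$. Third, if $\zeta$ is a root of unity of order $p^j$, then under $D_v[p^j]\cong O_v/p^j$ the form $d\zeta/\zeta$ is the class of an element $\xi_v$ with $|\xi_v|_v=p^{-1/(p-1)}|\fd_{K_v/\Q_p}|_v$.

Put $\varpi_v=1$ if $A$ has good reduction at $v$, and let $\varpi_v$ be a uniformizer of $K_v$ otherwise. For each $N\geq2$ there is a finite extension $\kappa/K_v$, with different dividing $\varpi_v$, such that every point of $A[N]$ extends to an $O_v$-point of the N\'eron model over $O_\kappa$. Indeed, at a bad place we adjoin a root of $T^N+\varpi_vT+\varpi_v$; ramification index $N$ suffices by Raynaud's uniformization. For $x\in A[N]$ and $\|\omega\|_v\leq1$, let $\langle x,\omega\rangle$ be the image of $x^*\omega\in\Omega_{O_v/O_\kappa}$ in $D_v/D_v[\varpi_v^2]$. This does not depend on $N$ or $\kappa$, since the compositum of two choices has different dividing $\varpi_v^2$. It is additive in $x$, and $\langle\beta x,\omega\rangle=\langle x,\beta^*\omega\rangle$ for $\beta\in R$.

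\begin{definition}
Let $x\in A_{\tor}$. For finite $v$, let $\|\cdot\|_{x,v}$ be the norm on $\Omega$ whose unit ball is $\{\omega:\|\omega\|_v\leq1,\ \langle x,\omega\rangle=0\}$. For infinite $v$, let $\|\cdot\|_{x,v}=\|\cdot\|_v$. For $\omega\neq0$ put
$$h_x(\omega)=\sum_v\log\|\omega\|_{x,v},\qquad h_x^+(\omega)=\sum_v\log^+\|\omega\|_{x,v}.$$
We use the same notation on powers of $A$.
\end{definition}

These norms are compatible with the action of $\Gal(\bar K/K)$ on the triples $(\omega,x,v)$. For $v\mid p$ the norm depends only on the $p$-primary part of $x$, and
\begin{equation}\label{eq:norms}
\|\omega\|_v\leq\|\omega\|_{x,v},\quad
\|\omega\|_{x+x',v}\leq\max(\|\omega\|_{x,v},\|\omega\|_{x',v}),\quad
\|\beta^*\omega\|_{x,v}\leq\|\omega\|_{\beta x,v}.
\end{equation}
The next lemma is essentially in \cite{Fo82}. We include the argument to show its uniformity in $p$.

\begin{lemma}\label{lem:fontaine}
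For $N\geq16$ there are numbers $\eta_v\geq0$ with $\sum_v\eta_v=O(\log\log N)$ such that, for all finite $v$ and all $\omega\in\Omega$,
$$\max_{u\in A[N]}\|\omega\|_{u,v}\geq e^{-\eta_v}|N|_v^{-1}\|\omega\|_v.$$
\end{lemma}

\begin{proof}
Take $\eta_v=-\log|\xi_v\varpi_v^2|_v$ if $v\mid N$, and $\eta_v=0$ otherwise. The bound on the sum follows from $\sum_{p\mid N}\log p/(p-1)=O(\log\log N)$.

Let $v\mid p$ and $p^j\,\|\,N$. We may assume that $|\xi_v|_v>p^{-j}$ and $\|\omega\|_v=1$. Let $\mathcal G$ be the $p$-divisible group of the formal group of $A$ at $v$, and let $h$ be its height. Its dual $\mathcal G'$ has dimension $h-g$. For $u\in\mathcal G[p^j]$ and $u'\in\mathcal G'[p^j]$, the Cartier pairing satisfies the Leibniz rule
$$d\log e(u,u')=u^*\alpha(u')+u'^*\alpha(u).$$
Here $\alpha(u')$ and $\alpha(u)$ are the invariant forms modulo $p^j$, on $\mathcal G$ and on $\mathcal G'$, obtained by pulling back $dT/T$. In dual bases $(u_i)$ and $(u_i')$ this reads $PP'\equiv\xi_vI\pmod{p^j}$. The matrices $P$ and $P'$ have size $h\times h$ and entries in $O_v$, and the first $g$ columns of $P$ represent the map $\omega\mapsto(u_i^*\omega)_i$. It follows that $\xi_vP^{-1}$ is integral. Hence some $u_i^*\omega\in O_v/p^j$ has absolute value at least $|\xi_v|_v$, which gives the claim.
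\end{proof}

For $z\in A_{\tor}$ put
$$\fa_z=\{\beta\in R:\beta z=0\},\qquad \fb_z=\{\gamma\in R\otimes\Q:\fa_z\gamma\subseteq R\}.$$
We now show that $h_z$ is large in every direction which is not accounted for by a small relation $\beta z=0$.

\begin{proposition}\label{prop:stable}
Let $z\in A_{\tor}$ have order $N\geq16$. If $\gamma\in\fb_z$ and $\omega\in\Omega$ satisfy $\gamma^*\omega\neq0$, then
$$-\log\|\gamma\|\leq C\max(h_z(\omega),\log\log N).$$
\end{proposition}

\begin{proof}
Fix a $K$-basis of $\Omega$, and scale $\omega$ so that one coordinate is $1$. Then $h_z^+(\omega)\leq h_z(\omega)+O(1)$. Put $t_0=\max(h_z^+(\omega),\log\log N)$. Let $S(z,t)$ be the span of the forms with $h_z^+\leq t$. Let $b>1$ be a constant, to be chosen below. There is $t\in[t_0,b^gt_0]$ with
$$S:=S(z,t)=S(z,bt).$$
By Cramer's rule, the reduced echelon basis $(\omega_i)$ of $S$ has $h_z^+(\omega_i)=O(t)$, and its coordinates have height $O(t)$. These two constants do not depend on $b$. The coordinates generate the field of definition $K_S$ of $S$, and $K_S\subseteq K(z)$. Our first aim is to bound its degree.

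Let $C_1\geq1$ be a constant. Call a prime $\fq$ of $K$ \emph{small} if it is a prime of good reduction, $\fq\nmid3N$, and its norm $q$ is at most $e^{C_1t}$. We claim that small primes split completely in $K_S$ if $b$ is large in terms of $C_1$.

Let $\sigma$ be a Frobenius element at any place above a small prime, and let $\mathbf z=(z,\sigma z,\dots,\sigma^{2g-1}z)\in A^{2g}$. Then $\sigma\mathbf z=\Phi\mathbf z$, where $\Phi$ is the companion matrix of the Weil polynomial. Its entries are integers of size $q^{O(1)}$. By (\ref{eq:norms}) there is $\theta=O(C_1t)$ such that, for all $t'$,
$$\Phi^*\sigma S(\mathbf z,t')=\Phi^*S(\Phi\mathbf z,t')\subseteq S(\mathbf z,t'+\theta).$$
Choose $t'\in[t,t+2g^2\theta]$ with $T:=S(\mathbf z,t')=S(\mathbf z,t'+\theta)$. Then $\Phi^*\sigma T=T$. Since $\Phi^*$ commutes with $\sigma$ and some power $\sigma^j$ with $j\geq1$ fixes $T$, the space $T$ is stable under $(\Phi^j)^*$. The eigenvalues of $\Phi$ are congruent to $1$ modulo $3$, so no ratio of two distinct ones is a root of unity. Hence $\Phi$ is a polynomial in $\Phi^j$. Thus $\Phi^*T=T$, and so $\sigma T=T$. Identify $\Omega$ with the forms on the first factor of $A^{2g}$. Cramer's rule gives
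$$S(z,t)\subseteq T\cap\Omega\subseteq S(z,O(t')).$$
For large $b$ this forces $T\cap\Omega=S$. So $\sigma S=S$, which proves the claim.

We now argue as Bombieri and Zannier do in \cite{BZ01}. Let $\xi$ be a coordinate of some $\omega_i$, of degree $D$ over $K$. At a small prime with $q\leq D/4$, the conjugates of $\xi$ reduce into $\mathbb P^1(\F_q)$. So at least $D^2/(q+1)-D\geq D^2/4q$ ordered pairs of distinct conjugates have the same reduction. For any one pair, the sum of $\log q$ over the primes at which this happens is $O(t)$, by the product formula. Therefore $\sum\log q/q=O(t)$, the sum being over the small primes with $q\leq D/4$. By Mertens' estimate this sum is at least $\min(\log D,C_1t)-O(\log\log N)$. We now fix $C_1$ large, and then $b$. It follows that $\log D=O(t)$, and hence $\log[K_S:K]=O(t)$.

Let $H$ be the group generated by the conjugates of $z$ over $K_S$. The isogeny theorem of Masser and W\"ustholz \cite{MW95} gives a bound which is polynomial in the degree of the ground field \cite[Thm. 1.4]{GR14}. So there is an isogeny $A/H\to A$ of degree $D'=e^{O(t)}$. The composite $A\to A/H\to A$ lies in $\fa_z$. Hence $D'u\in H$ for every point $u$ killed by $\fa_z$. Put $\beta=N\gamma\in R$. Then $\fa_z$ kills $\beta A[N]$. By Lemma \ref{lem:fontaine} and (\ref{eq:norms}), for finite $v$,
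$$\|\gamma^*\omega_i\|_v=|N|_v^{-1}\|\beta^*\omega_i\|_v\leq e^{\eta_v}\max_{u\in A[N]}\|\omega_i\|_{\beta u,v}\leq e^{\eta_v}|D'|_v^{-1}\max_{u\in H}\|\omega_i\|_{u,v}.$$
For each $p$, the $p$-primary part of $H$ is generated by the $p$-primary parts of at most $2g$ conjugates $z'$ of $z$ over $K_S$. As $\omega_i$ is defined over $K_S$, the sum $\sum_{v\mid p}\log^+\|\omega_i\|_{z',v}$ is the same for all of them. So the finite places contribute at most $O(t)$ to $\sum_v\log\|\gamma^*\omega_i\|_v$. The infinite places contribute at most $\log\|\gamma\|+O(t)$. Since $\omega\in S$, we have $\gamma^*\omega_i\neq0$ for some $i$. For this $i$ the whole sum is at least $-O(1)$ by the product formula. Thus $-\log\|\gamma\|\leq O(t)=O(t_0)$.
\end{proof}

When $A$ is simple, the next lemma holds with $\varphi=\nu=1$. In general it selects a coset of small degree through $z$, along which all directions have large height. Let $\rho$ be the rank of $R$.

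\begin{lemma}\label{lem:coset}
Let $\Lambda\geq2$, and let $z\in A_{\tor}$ have order $N$, large in terms of $\Lambda$. There are a number $t$ with $\Lambda^{-\rho}(\log N)/2\rho\leq t\leq\log N$, a nonzero $\varphi\in R$, and an integer $\nu\geq1$ such that
\begin{enumerate}
\item $\varphi^2=\nu\varphi$ and $\varphi z=\nu z$;
\item $\nu\leq e^{Ct}$ and $\|\varphi\|\leq e^{Ct}$;
\item $h_z(\omega)\geq\Lambda t/C$ for all nonzero $\omega\in\varphi^*\Omega$.
\end{enumerate}
The constant $C$ does not depend on $\Lambda$.
\end{lemma}

\begin{proof}
The lattice $\fb_z$ has bounded index in the dual of $\fa_z$ for the trace form of the semisimple algebra $R\otimes\Q$. Since $[R:\fa_z]\geq N$, Minkowski's theorem gives a nonzero element of $\fb_z$ of norm $O(N^{-1/\rho})$. Let $\fr(t)$ be the right ideal of $R\otimes\Q$ generated by the elements of $\fb_z$ of norm at most $e^{-t}$. Among the numbers $\Lambda^{-i}(\log N)/2\rho$ with $1\leq i\leq\rho$ there is a $t$ with
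$$\fr:=\fr(t)=\fr(\Lambda t)\neq0.$$

At most $\dim\fr$ successive minima of $\fb_z$ are $\leq e^{-t}$. By Mahler's transference theorem, $\fa_z$ contains $\rho-\dim\fr$ independent elements $\beta_i$ of norm $O(e^t)$. If $\gamma\in\fb_z$ and $\|\gamma\|\leq e^{-\Lambda t}$, then $\beta_i\gamma\in R$ has norm $O(e^{-t})$, so it is zero. Counting dimensions, we see that the $\beta_i$ span the left annihilator of $\fr$.

This left ideal has a right identity. So the linear system $\beta_if=\beta_i$ has a solution $f\in\sum\Q\beta_i$. By Cramer's rule we can choose $f$ and $\nu\geq1$ such that $\nu f\in\sum\Z\beta_i$ and $\nu,\|\nu f\|\leq e^{O(t)}$. Then $f$ is idempotent, and $1-f$ is a nonzero element of $\fr$. So $\varphi=\nu(1-f)$ satisfies (1) and (2).

Let $\omega\in\varphi^*\Omega$ be nonzero. Then $\varphi^*\omega=\nu\omega\neq0$. Since $\varphi\in\fr(\Lambda t)$, some $\gamma\in\fb_z$ with $\|\gamma\|\leq e^{-\Lambda t}$ has $\gamma^*\omega\neq0$. Now (3) follows from Proposition \ref{prop:stable}.
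\end{proof}

The norms $\|\cdot\|_{z,v}$ are useful because they control leading Taylor coefficients. This remains true for algebraic functions once their denominators are cleared, as in Eisenstein's theorem.

\begin{lemma}\label{lem:jets}
Let $\kappa'/\kappa$ be a totally ramified extension of finite extensions of $\Q_p$. Let $\mathcal O=O_\kappa[[u_1,\dots,u_g]]$, and let $z$ be a point with coordinates in the maximal ideal of $O_{\kappa'}$. Let $w_1,\dots,w_J\in\kappa'[[u-z]]$ be roots of monic polynomials over $\mathcal O$ whose discriminants $\delta_i$ do not vanish at $z$. Let $k\geq0$, and let $f$ lie in the $\mathcal O$-algebra generated by the series $\delta_i^{2k}w_i^j$, $j\geq0$. If $f$ vanishes to order at least $k$ at $z$, then its term of degree $k$ lies in $\Sym^k\NN_0$, where
$$\NN_0=\Big\{\sum c_i\,du_i:\ c_i\in O_{\kappa'},\ \sum c_i\,dz_i=0\text{ in }\Omega_{O_{\kappa'}/O_\kappa}\Big\}.$$
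\end{lemma}

\begin{proof}
Let $\tau$ be a uniformizer of $\kappa'$ with minimal polynomial $P$, and write $z_i=\chi_i(\tau)$ with $\chi_i\in O_\kappa[T]$. Put
$$\mathcal S=O_\kappa[[T,U_1,\dots,U_g]]/I^{k+1},\qquad I=(P(T),U_1,\dots,U_g).$$
The quotients $I^j/I^{j+1}$ are free over $O_{\kappa'}$ on the monomials of degree $j$ in $P$ and the $U_i$. Taylor expansion identifies $\mathcal S[1/p]$ with $\kappa'[[T-\tau,U]]$ modulo terms of degree $>k$. Substitute $u_i=\chi_i(T)+U_i$. This maps $\mathcal O$ into $\mathcal S$, and $\kappa'[[u-z]]$ into $\mathcal S[1/p]$.

Let $w$ be one of the $w_i$, with polynomial $Q$ and discriminant $\delta$. Lift $w(z)\in O_{\kappa'}$ to $w_0\in\mathcal S$, and put $Q_0=Q(w_0)\in I$ and $Q_1=Q'(w_0)$. The element $Q_1$ is invertible in $\mathcal S[1/p]$. Solving $Q(w_0+Q_1y)=0$ for $y$ by iteration shows that $w\in\mathcal S[Q_0/Q_1^2]$. Now $\delta\in(Q_0,Q_1)$ and $Q_0^{k+1}=0$. Therefore $\delta^{2k}\mathcal S[Q_0/Q_1^2]\subseteq\mathcal S$.

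So $f$ maps into $\mathcal S$. It maps into $I^k$, because $\mathcal S/I^k$ is torsion-free. Hence its term of degree $k$ lies in $\Sym^k$ of the lattice generated by $P'(\tau)\,dT$ and the forms $du_i-\chi_i'(\tau)\,dT$. This term involves only the $du_i$. Since $\Omega_{O_{\kappa'}/O_\kappa}=(O_{\kappa'}/P'(\tau))\,d\tau$, the lattice meets the span of the $du_i$ in $\NN_0$, which is a direct summand. The lemma follows.
\end{proof}

Now let $\pi:Y\to A$ be a cover of degree $d$. Fix a symmetric, very ample, rigidified line bundle $\LL$ on $A$, large enough that some $w\in H^0(Y,\pi^*\LL)$ generates $K(Y)$ over $K(A)$. Then $w$ is a root of a monic polynomial $Q$ of degree $d$ whose coefficients are sections of powers of $\LL$. Let $\delta$ be the discriminant of $Q$. We give $\LL$ its canonical metrics. Thus $[a]^*\LL\cong\LL^{a^2}$ isometrically, and torsion points have height zero.

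\begin{definition}
Let $E/F$ be an extension of number fields containing $K$. Let $X$ be a translate of a nonzero abelian subvariety of $A$ by a point of $A(F)$, and let $z\in X(E)$. An \emph{independent system} at $z$ is a finite family $(w_a)_{a\in\JJ}$ of formal sections at $z$ of bundles $\LL^{\alpha_a}|_X$, with coefficients in $E$, which has the following properties for some $d'$ with $2\leq d'\leq d$.
\begin{enumerate}
\item Each $w_a$ is a root of a monic polynomial of degree $d'$ whose coefficients are $F$-rational sections of powers of $\LL|_X$, and whose discriminant is nonzero at $z$.
\item Over $\bar K(X)$ these polynomials are irreducible, and the Galois group of their product is the direct product of their Galois groups.
\end{enumerate}
An \emph{$s$-complex} is a nonempty family $\Sigma$ of subsets of $\JJ$ of size at most $s$ which is closed under taking subsets. Its maximal members are its \emph{facets}. We define the $F$-vector space
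$$V(\Sigma,m)=\bigoplus_{(i_a)}H^0\big(X,\LL^{m-\sum i_a\alpha_a}\big)\prod_aw_a^{i_a},$$
where $0\leq i_a<d'$ and the support of $(i_a)$ lies in $\Sigma$. We put
$$\tau(\Sigma)=\limsup_{m\to\infty}\frac1m\max\{\mathrm{ord}_zf:0\neq f\in V(\Sigma,m)\}.$$
\end{definition}

The following lemma plays the role of a zero estimate. It finds a complex whose orders of vanishing have a prescribed size. Its use of derivatives goes back to Shidlovskii's lemma.

\begin{lemma}\label{lem:zero}
Suppose that $\binom{|\JJ|}{s}>[E:F]$ and $0<\mu<1$. There is an $s$-complex $\Sigma$ with the following properties, where $C_s\geq1$ depends only on $s$ and $d$.
\begin{enumerate}
\item Either $\Sigma=\{\emptyset\}$ or $\tau(\Sigma)<C_s\mu$.
\item For infinitely many $m$, the elements of $V(\Sigma,m)$ of order at least $\mu m/4g$ form a subspace of dimension at least $C_s^{-1}\dim V(\Sigma,m)$.
\end{enumerate}
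\end{lemma}

\begin{proof}
Let $r=\dim X$ and $h(m)=\dim H^0(X,\LL^m)=m^rh(1)$. Vanishing to order $m$ imposes at most $[E:F]m^r$ linear conditions over $F$. So the complex of all sets of size at most $s$ has $\tau\geq1$. Choose a minimal complex $\Sigma_0$ with $\tau(\Sigma_0)>\mu$, and let $e$ be its number of facets. Then $\dim V(\Sigma_0,m)\leq ed^sh(m)$.

Fix $\mu'$ with $\mu<\mu'<\tau(\Sigma_0)$. For infinitely many $m_0$ there is a nonzero $f\in V(\Sigma_0,m_0)$ of order at least $\mu'm_0$. If $m_0$ is large, then by minimality $f$ involves a monomial with support $S$ for every facet $S$. Let $\epsilon_a$ denote averaging over the $a$-th factor of the Galois group, and put
$$\epsilon_S=\prod_{a\in S}(1-\epsilon_a)\prod_{a\notin S}\epsilon_a.$$
These are orthogonal idempotents. The operator $\epsilon_S$ kills the monomials whose support does not contain $S$, and it is injective on the $\bar K(X)$-span of those with support $S$. Hence $\epsilon_Sf\neq0$ for every facet $S$. So the conjugates of $f$ span a $\bar K$-space of dimension at least $e$.

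Trivialize $\LL$ by a global section. By the criterion of generalized Wronskians, there are $e$ invariant derivatives of $f$, of order less than $e$, which are linearly independent over $F(X)$. The $F(X)$-span of the monomials of $\Sigma_0$ is a sum of fields, so it is stable under derivations. After multiplication by a section independent of $m_0$, our $e$ derivatives therefore lie in $V(\Sigma_0,m_0+m_1)$, with $m_1$ independent of $m_0$. For large $m_0$ they vanish to order at least $\mu m_0$. Put $m=4gm_0$ and multiply them by $H^0(X,\LL^{m-m_0-m_1})$. Since $(1-1/4g)^r\geq3/4$, we obtain a subspace of $V(\Sigma_0,m)$ of dimension at least $\frac23eh(m)$ whose elements have order at least $\mu m/4g$.

If $e\geq6d^s$, let $\Sigma$ be $\Sigma_0$ with one facet removed. Then $\tau(\Sigma)\leq\mu$, and dimensions drop by at most $d^sh(m)\leq\frac16eh(m)$. If $e<6d^s$, let $\Sigma=\Sigma_0$. Then $\Sigma$ involves at most $se$ indices, and taking norms to $F(X)$ gives $\tau(\Sigma)\leq d^{se}\tau(\{\emptyset\})$. This is at most $d^{se}\mu$ unless $\Sigma=\{\emptyset\}$. In both cases (1) and (2) hold.
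\end{proof}

We come to the central step.

\begin{proposition}\label{prop:central}
Let $y\in Y(L)$, and suppose that $x=\pi(y)$ is a torsion point of sufficiently large order with $\delta(x)\neq0$. Then there is a nonzero abelian subvariety $B\subseteq A$ such that the normalization of the geometric component of $\pi^{-1}(x+B)$ through $y$ is unramified over $x+B$.
\end{proposition}

\begin{proof}
Choose $z$ with $d!\,z=x$, and let $N$ be its order. Let $\Lambda$ be a large constant, to be fixed at the end. No implied constant below depends on $\Lambda$, and $N$ is assumed large in terms of $\Lambda$. Take $t,\varphi,\nu$ from Lemma \ref{lem:coset}. Put $B=\varphi(A)$, $r=\dim B$ and $X=z+B$. The degree of $B$ is at most $(\varphi^*\LL)^r\cdot\LL^{g-r}\leq e^{O(t)}$. We assume that the conclusion fails for this $B$.

Choose $z'$ with $\nu z'=z$. Then $b=z-\varphi z'$ lies in $A[\nu]\cap X$. The map
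$$\psi:A\to X,\qquad\psi(u)=\varphi u+b,$$
is surjective and sends $z'$ to $z$. By (\ref{eq:norms}), $h_{z'}\geq h_z$.

\emph{Step 1: an independent system.}
Pull $Y$ back along $[d!]:X\to x+B$. The monodromy group of $Y$ over $x+B$ is a subgroup of $S_d$, and its quotient by the subgroup generated by inertia is a quotient of $\pi_1(x+B)$. This quotient is killed by the pull-back. So the component of the pull-back through $(z,y)$ has a monodromy group $\Gamma$ generated by inertia. By our assumption it has degree $d'\geq2$ over $X$.

Take $c$ from Corollary \ref{cor:conj}. For each prime $q\nmid N$ and $a=q^c$, the point $(z,y)$ has a conjugate $(az,y_a)$ which is rational over $K(z,y)$. It lies on a conjugate of the above component, over the coset $aX$. As $\nu z\in B$, there are at most $\nu$ such cosets and at most $\nu d$ such components. Each has a branch divisor of degree at most $e^{O(t)}$. Let $q$ range over $[e^{Ct},2e^{Ct}]$ for a large constant $C$. By the pigeonhole principle there is a set $\JJ$ of $J=\lceil e^t\rceil$ pairwise coprime integers $a\leq e^{O(t)}$ for which the points $(az,y_a)$ lie on one component $Y'$, over one coset $X'$. If $\Delta\subset X'$ is the branch divisor of $Y'$, we also have $a^2>J\deg\Delta$.

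Consider the pull-backs of $Y'$ along the maps $[a]:X\to X'$. Each has monodromy group $\Gamma$, as $\Gamma$ is generated by inertia. We claim that their joint monodromy group is $\Gamma^J$. Fix $a\in\JJ$, a component $D$ of $\Delta$, and a point $u_0\in[a]^{-1}D$. The set $B[a]$ is cut out by sections of $\LL^{a^2}$, and it is permuted by each $a'\in\JJ\smallsetminus\{a\}$. By B\'ezout's theorem, at most $a^{2r-2}\deg\Delta$ points $u\in B[a]$ satisfy $a'(u_0+u)\in\Delta$. Hence some $u_0+u$ lies in none of the divisors $[a']^{-1}\Delta$. So $[a]^{-1}D$ has a component along which only the $a$-th cover ramifies. As $D$ varies, the corresponding inertia groups and their conjugates generate the $a$-th factor of $\Gamma^J$. This proves the claim.

Let $F_0=K(A[\nu])$, let $F$ be the field of definition of $Y'$ over $F_0$, and let $E=F(z',y)$. Expand $w$ at $y_a$ and pull it back along $[d!\,a]$. This gives a formal section $w_a$ of $\LL^{\alpha_a}|_X$ at $z$, where $\alpha_a=(d!\,a)^2$. The $w_a$ form an independent system. Each is a root of $Q_a=[d!\,a]^*Q$, whose discriminant $\delta_a=[d!\,a]^*\delta$ does not vanish at $z$.

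\emph{Step 2: the different of $F$.}
We claim that
\begin{equation}\label{eq:diff}
-\sum_{v\nmid\infty}\log|\fd_{F/K}|_v=O(t).
\end{equation}
The extension $F_0/K$ is Galois of degree at most $\nu^{4g^2}$, and it is unramified outside $\nu$ and the bad primes. By Hensel's bound on the different it contributes $O(t)$. Since $[F:F_0]\leq d$, any fixed finite set of rational primes contributes $O(1)$ for $F/F_0$. For the remaining primes, choose a point $(u,y_u)\in Y'$ with $\delta(d!\,u)\neq0$, where $u$ is the sum of a point of $A[\nu]$ and a point of $2$-power order. Then $F\subseteq F_0(u,y_u)$. Outside a fixed finite set of primes, $F_0(u)/F_0$ is unramified and the different of $F_0(u,y_u)/F_0(u)$ divides $\delta(d!\,u)$. As $u$ has height zero, these primes also contribute $O(1)$.

\emph{Step 3: the auxiliary space.}
We have $[E:F]\leq d(N\nu)^{2g}\leq N^{O(1)}$, while $J$ is at least a positive power of $N$ depending on $\Lambda$. So $\binom Js>[E:F]$ for some $s\geq1$ which is independent of $N$. Let $\alpha=\max\alpha_a$ and $\mu=\alpha^{-2}$. Then $\log(1/\mu)=O(t)$, and $\mu\alpha\to0$ as $N\to\infty$.

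Take $\Sigma$ from Lemma \ref{lem:zero}. With $N$ fixed, let $m\to\infty$ through the values in part (2) of that lemma, and put $M=\lceil C_s\mu m\rceil$. Unless $\Sigma=\{\emptyset\}$, every nonzero element of $V(\Sigma,m)$ has order at most $M$. Let $V\subseteq V(\Sigma,m)$ be spanned by the elements
\begin{equation}\label{eq:basis}
f_0\prod_{a\in S}\delta_a^{2M}w_a^{i_a}\qquad(S\in\Sigma,\ 1\leq i_a<d'),
\end{equation}
where $f_0$ is a section of the appropriate power of $\LL|_X$. The degree of $f_0$ is $m-O(sM\alpha)$. So $V$ has relative codimension $O(sC_s\mu\alpha)$, which is less than $1/2C_s$ for large $N$. Let $V_k\subseteq V$ consist of the elements of order at least $k$, let $r_k=\dim V_k/V_{k+1}$, and let $\bar k=\sum kr_k/\dim V$. Then
\begin{equation}\label{eq:mean}
\bar k\geq\frac{\mu m}{8gC_s}\geq\frac{M}{16gC_s^2}.
\end{equation}

The ring $\bigoplus_jH^0(A,\LL^j)$ is a finite module over its image under $[2]^*$. By iteration, $H^0(A,\LL^j)$ is spanned by products of $O(\log j)$ sections $[2^i]^*f_i$, with the $f_i$ in a fixed finite set. For large $j$ these restrict to a spanning set on $X$. So $V$ has a basis of elements (\ref{eq:basis}) with $\sup\|f_0\|_v\leq C_v^{\log m}$. Here and below $C_v\geq1$ is a constant, equal to $1$ outside the places above a fixed finite set. We declare this basis orthonormal at all places. Then $V$ has arithmetic degree zero.

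\emph{Step 4: local estimates.}
Let $\NN$ be the space $\varphi^*\Omega$ with the norms $\|\cdot\|_{z',v}$. For $f\in V_k$ let
$$\ell_k(f)\in\LL^m_z\otimes\Sym^k\NN$$
be the term of degree $k$ of $\psi^*f$ at $z'$. The kernel of $\ell_k$ is $V_{k+1}$. We claim that, whenever $r_k\neq0$,
\begin{equation}\label{eq:local}
\sum_v\log\|\ell_k\|_v\leq O(tk)+O(sM)+o(m).
\end{equation}

Let $v$ be finite. Let $\kappa$ be the compositum of $F_v$, a field as in the definition of $\langle z',\cdot\rangle$, and a large unramified extension. Then $z'$ lies in a residue polydisc of the N\'eron model with ring $O_\kappa[[u_1,\dots,u_g]]$, and $\kappa'=\kappa E_v$ is totally ramified over $\kappa$. On this polydisc $\psi^*\LL$ has a $\kappa$-rational generator of constant norm, equal to $1$ at good places. At bad places this holds because the canonical metric on the identity component comes from the cubical extension \cite{MB85}. After rescaling by elements of $\kappa$, the pull-backs of $f_0$ and of the coefficients of $Q_a$ become integral power series. The rescaling costs a factor at most $C_v^{sM+\log m}$ in each element (\ref{eq:basis}). Since $k\leq M$ or $\Sigma=\{\emptyset\}$, Lemma \ref{lem:jets} applies. Its lattice $\NN_0$, multiplied by $\fd_{\kappa/K_v}$, lies in the unit ball of $\|\cdot\|_{z',v}$. Hence
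$$\|\ell_k\|_v\leq C_v^{sM+\log m}\,|\varpi_v\fd_{F/K}|_v^{-k}.$$

Let $v$ be infinite. In exponential coordinates at $z'$ there is a ball, of radius $\varrho\geq e^{-O(t)}$, on which $\psi^*\LL$ has a holomorphic generator with norm between $e^{-\mu}$ and $e^\mu$. In this trivialization $f_0$ is bounded by $e^{O(M)}$, and the coefficients of $Q_a$ are $O(1)$. Put $\lambda_a=|\delta_a(z)|=O(1)$. On the ball of radius $\varrho\lambda_a/C$ we have $\lambda_a/2\leq|\psi^*\delta_a|\leq2\lambda_a$. So on that ball $\psi^*w_a$ is holomorphic and $O(1)$. By Cauchy's inequality, the term of degree $j\leq M$ of $\psi^*(\delta_a^{2M}w_a^{i_a})$ has norm at most
$$O(1)\,(2\lambda_a)^{2M}(C/\varrho\lambda_a)^j\leq e^{O(M)}\varrho^{-j}.$$
Multiplying at most $s+1$ series and summing over the basis, we get
$$\log\|\ell_k\|_v\leq O(tk)+O(sM)+o(m).$$
Together with (\ref{eq:diff}), this proves (\ref{eq:local}). The same local bounds hold for all conjugates of $\ell_k$ over $F$.

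\emph{Step 5: slopes.}
We use two facts about a hermitian vector bundle $\NN$ of rank at most $g$ over a number field \cite{GR13}. By the absolute Siegel lemma, it has a nonzero vector over $\bar K$ of height at most $-\hat\mu_{\max}(\NN)+O(1)$. Also, $\hat\mu_{\max}(\Sym^k\NN)\leq k(\hat\mu_{\max}(\NN)+O(1))$. Since $\LL_z$ has degree zero, Lemma \ref{lem:coset}(3) gives
$$\hat\mu_{\max}(\LL_z^m\otimes\Sym^k\NN)\leq-k(\Lambda t/C-O(1)).$$
After extension of scalars, the conjugates of $\ell_k$ embed $V_k/V_{k+1}$ in the direct sum of the conjugates of this bundle, which has the same maximal slope. Bost's slope inequality \cite[Prop. 4.6]{Bo01} bounds the degree of $V$ by the sum, weighted by the $r_k$, of the maximal slopes of the targets and the heights of the embeddings. Dividing by $\dim V$, we get
$$0\leq-\bar k\,(\Lambda t/C-O(t))+O(sM)+o(m).$$
Fix $\Lambda$ so large that the bracket is at least $t$. By (\ref{eq:mean}), letting $m\to\infty$ gives $t=O(sC_s^2)$. The right side is independent of $N$, whereas $t\geq\Lambda^{-\rho}(\log N)/2\rho$. For large $N$ this is a contradiction.
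\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $K$ be a finitely generated field of characteristic zero, $L/K$ a linear extension, and $\pi:Y\to A$ a ramified cover of an abelian variety over $K$. Then $A_{\tor}\cap\pi(Y(L))$ is not Zariski dense in $A$.
\end{theorem}

\begin{proof}
First let $K$ be a number field. By Remark \ref{rem:enlarge} we may make the assumptions stated before Corollary \ref{cor:conj}. Suppose that the set is dense, with $\dim A$ minimal. By purity, the branch locus $\Delta$ of $\pi$ is a nonzero divisor. Let $A_0\neq A$ be the identity component of its stabilizer, and let $A_1$ be a complement of $A_0$ up to isogeny.

Suppose that $A_0\neq0$. The preimage of $A\smallsetminus\Delta$ in $A_1\times A_0$ is a product $U\times A_0$. So the pull-back of $Y$ along $(u_1,u_0)\mapsto u_1+d!\,u_0$ is geometrically of the form $Y_1\times A_0$. Each of its components is \'etale and surjective over $Y$, so each component of $Y_1$ is a ramified cover of $A_1$. Points of $Y(L)$ above torsion points lift to $L$-points of the pull-back, since $L\supseteq K(A_{\tor})$. After enlarging $K$, some component of $Y_1$ contradicts minimality. Thus $A_0=0$.

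Choose a sequence $y_j\in Y(L)$ above torsion points $x_j$ such that every proper closed subset of $Y$ contains only finitely many terms. For large $j$, Proposition \ref{prop:central} provides $B_j\neq0$. It is defined over $K$, so the conclusion of the proposition holds with the same $B_j$ for all conjugates of $y_j$. Embed $\bar K$ in $\C$ and choose unit vectors $\xi_j\in\mathrm{Lie}\,B_j(\C)$. We may assume that $\xi_j\to\xi$.

Since $A_0=0$, the divisor $\Delta$ is not invariant under $\exp(\C\xi)$. So $\xi$ is transverse to some component of $\Delta$ at its general point. Above such a point there is $y_\infty\in Y(\C)$ near which $\pi$ has the form $(u_1,\dots,u_g)\mapsto(u_1^e,u_2,\dots,u_g)$, with $e\geq2$. The $y_j$ have height zero for $\pi^*\LL$. By Yuan's theorem \cite[Thm. 3.1]{Yu08}, their Galois orbits are equidistributed for the normalized pull-back of Haar measure. Hence there are conjugates $y_j'$ of $y_j$ with $y_j'\to y_\infty$.

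For large $j$, a small disc through $\pi(y_j')$ in the direction $\xi_j$ meets $\Delta$ transversally near $\pi(y_\infty)$. A loop in this disc around the point of intersection moves $y_j'$, and it is contractible in $\pi(y_j')+B_j$. This contradicts Proposition \ref{prop:central} and settles the case of number fields.

In general, after enlarging $K$, spread $A$, its endomorphisms and $\pi$ out over a smooth variety with function field $K$, defined over a number field. Shrink this variety so that all fibres of $\pi$ are ramified covers. By \cite[Cor. 1.5]{No95} it has a closed point $s$ such that $A_s$ has the same geometric endomorphism ring as $A$. Let $k$ be the residue field of $s$. Local parameters at $s$ embed $\bar K$ in a field of iterated Puiseux series over $\bar k$. The action on coefficients gives a continuous homomorphism $\Gal(\bar k/k)\to\Gal(\bar K/K)$ for which specialization is equivariant. The kernel of $\Gal(\bar k/k)\to\Gal(L/K)$ cuts out a linear extension $L_s/k$, and $Y(L)$ specializes into $Y_s(L_s)$. By the first case and Raynaud's theorem \cite{Ra83}, the torsion points in $\pi(Y_s(L_s))$ lie in finitely many torsion translates of proper abelian subvarieties of $A_s$. Specialization is bijective on torsion points and, by the choice of $s$, on abelian subvarieties. The theorem follows.
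\end{proof}

The irreducibility statement follows by passing to the Galois closure.

\begin{theorem}\label{thm:irred}
Let $K$, $L$ and $A$ be as in Theorem \ref{thm:main}, and let $\pi:Y\to A$ be a cover with no unramified subcover of degree $>1$ over $\bar K$. Then the points $x\in A_{\tor}$ for which $\pi^{-1}(x)$ is reducible over $L(x)$ are not Zariski dense. If $A$ is geometrically simple, there are only finitely many of them.
\end{theorem}

\begin{proof}
We may assume that $L\supseteq K(A_{\tor})$, and that the geometric Galois closure $\tilde Y\to A$ and its group $\Gamma$ are defined over $K$. Let $\Gamma_0$ be the subgroup generated by inertia. By the hypothesis and purity, $\Gamma_0$ is transitive on the sheets of $Y$. Let $x\in A_{\tor}$ lie outside the branch locus, and let $H\leq\Gamma$ be a decomposition group at $x$ over $L$. Then $\tilde Y/H$ has an $L$-point above $x$. If $H\not\supseteq\Gamma_0$, this cover is ramified. There are finitely many such covers, so by Theorem \ref{thm:main} we have $H\supseteq\Gamma_0$ for all $x$ outside a proper closed subset. For these $x$ the fibre is irreducible. The last assertion follows from \cite{Ra83}.
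\end{proof}

Recall that $A$ has the \emph{weak Hilbert property} over a field $M$ if, for any finitely many ramified covers $\pi_i:Y_i\to A_M$, the set $A(M)\smallsetminus\bigcup_i\pi_i(Y_i(M))$ is Zariski dense.

\begin{corollary}
Let $K$, $L$ and $A$ be as in Theorem \ref{thm:main}, and let $M$ be an intermediate field of $L/K$ such that $A(M)_{\tor}$ is Zariski dense. Then $A$ has the weak Hilbert property over $M$. In particular, $A$ has the weak Hilbert property over $K(A_{\tor})$.
\end{corollary}

\begin{proof}
The covers $\pi_i$ are defined over a finite extension of $K$ in $M$. By Theorem \ref{thm:main}, the torsion points in $\bigcup_i\pi_i(Y_i(M))$ lie in a proper closed subset. The remaining points of $A(M)_{\tor}$ are Zariski dense.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFP23}
L. Bary-Soroker, A. Fehm, and S. Petersen.
Ramified covers of abelian varieties over torsion fields.
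{\em J. Reine Angew. Math.}, 805, 2023. arXiv:2206.01582.

\bibitem{BFW16}
L. Bary-Soroker, A. Fehm, and G. Wiese.
Hilbertian fields and Galois representations.
{\em J. Reine Angew. Math.}, 712:123--139, 2016.

\bibitem{BZ01}
E. Bombieri and U. Zannier.
A note on heights in certain infinite extensions of $\Q$.
{\em Rend. Lincei Mat. Appl.}, 12:5--14, 2001.

\bibitem{Bo01}
J.-B. Bost.
Algebraic leaves of algebraic foliations over number fields.
{\em Publ. Math. IH\'ES}, 93:161--221, 2001.

\bibitem{CDT25}
F. Calegari, V. Dimitrov, and Y. Tang.
The unbounded denominators conjecture.
{\em J. Amer. Math. Soc.}, 38, 2025.

\bibitem{CDJLZ22}
P. Corvaja, J. L. Demeio, A. Javanpeykar, D. Lombardo, and U. Zannier.
On the distribution of rational points on ramified covers of abelian varieties.
{\em Compos. Math.}, 158:2109--2155, 2022.

\bibitem{DDMS99}
J. D. Dixon, M. P. F. du Sautoy, A. Mann, and D. Segal.
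{\em Analytic pro-$p$ groups}.
Cambridge University Press, second edition, 1999.

\bibitem{DZ07}
R. Dvornicich and U. Zannier.
Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps).
{\em Duke Math. J.}, 139:527--554, 2007.

\bibitem{Fo82}
J.-M. Fontaine.
Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux.
{\em Invent. Math.}, 65:379--409, 1982.

\bibitem{GR13}
\'E. Gaudron and G. R\'emond.
Minima, pentes et alg\`ebre tensorielle.
{\em Israel J. Math.}, 195:565--591, 2013.

\bibitem{GR14}
\'E. Gaudron and G. R\'emond.
Polarisations et isog\'enies.
{\em Duke Math. J.}, 163:2057--2108, 2014.

\bibitem{J10}
M. Jarden.
Diamonds in torsion of abelian varieties.
{\em J. Inst. Math. Jussieu}, 9:477--480, 2010.

\bibitem{LP11}
M. J. Larsen and R. Pink.
Finite subgroups of algebraic groups.
{\em J. Amer. Math. Soc.}, 24:1105--1158, 2011.

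\bibitem{MW95}
D. Masser and G. W\"ustholz.
Factorization estimates for abelian varieties.
{\em Publ. Math. IH\'ES}, 81:5--24, 1995.

\bibitem{MB85}
L. Moret-Bailly.
Pinceaux de vari\'et\'es ab\'eliennes.
{\em Ast\'erisque}, 129, 1985.

\bibitem{No95}
R. Noot.
Abelian varieties---Galois representation and properties of ordinary reduction.
{\em Compos. Math.}, 97:161--171, 1995.

\bibitem{Ra83}
M. Raynaud.
Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de torsion.
In {\em Arithmetic and Geometry I}, pages 327--352. Birkh\"auser, 1983.

\bibitem{Se86}
J.-P. Serre.
R\'esum\'e des cours de 1985--1986.
In {\em \OE uvres IV}, no. 136. Springer, 2000.

\bibitem{Th13}
C. Thornhill.
Abelian varieties and Galois extensions of Hilbertian fields.
{\em J. Inst. Math. Jussieu}, 12, 2013. arXiv:1103.2333.

\bibitem{Wi02}
J.-P. Wintenberger.
D\'emonstration d'une conjecture de Lang dans des cas particuliers.
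{\em J. Reine Angew. Math.}, 553:1--16, 2002.

\bibitem{Yu08}
X. Yuan.
Big line bundles over arithmetic varieties.
{\em Invent. Math.}, 173:603--649, 2008.

\bibitem{Za10}
U. Zannier.
Hilbert irreducibility above algebraic groups.
{\em Duke Math. J.}, 153:397--425, 2010.

\end{thebibliography}
\end{document}
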